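\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\VM}{\mathrm V_M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\textbf{Step (#1)}.}
\begin{document}

\title[Sharp integral bounds for scalar curvature]{Sharp Integral Bounds for Scalar Curvature on Three-Manifolds with Maximal Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete three-manifold with non-negative Ricci curvature and asymptotic volume ratio $V>0$, we prove that every limit point of $r^{-1}\int_{B_q(r)}R$, as $r\to\infty$, lies between $8\pi(1-V)$ and $4\pi(V^{-1}-V)$. This answers Yau's question affirmatively for three-manifolds with maximal volume growth. Both constants are optimal for every $V$, and the limit need not exist. In particular, the Chen--Xu--Zhang conjecture, which predicts the limit $8\pi(1-V)$, is false.
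\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be complete and non-compact with $Rc\ge0$. Denote its scalar curvature by $R$ and its asymptotic volume ratio by $\VM$. Looking for an analogue of Cohn-Vossen's inequality, Yau \cite[Problem 9]{Yau} asked whether $r^{2-n}\int_{B_q(r)}R$ stays bounded as $r\to\infty$. Petrunin \cite{Pet} proved this for non-negative sectional curvature. In general the answer is negative, by the examples of Hao--Zhu \cite{HZ}, Xu \cite{Xu3} and Cheng \cite{Ch}, all of which have $\VM=0$. For maximal volume growth, that is $\VM>0$, boundedness is predicted by a conjecture of Naber \cite[Conjecture 2.18]{Na}, whose K\"ahler case was proved by Jiang--Liu \cite{JLiu}.

For $n=3$ and $\VM>0$, Chen, Xu and Zhang \cite[Theorem 1.5]{CXZ}, refining \cite{Xu1}, obtained
\begin{equation}\label{weighted}
\lim_{r\to\infty}\frac1r\int_{b\le r}R\,|\nabla b|=8\pi(1-\VM),
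\end{equation}
where $1/b$ is the Green function with pole $q$. They proposed that the weight can be dropped.

\begin{conj}[{\cite[Conjecture 1.7]{CXZ}}]\label{conj}
If $M^3$ is complete with $Rc\ge0$ and $\VM>0$, then $r^{-1}\int_{B_q(r)}R\to8\pi(1-\VM)$.
\end{conj}

This holds if $M$ has a pole \cite{Xu2} or non-negative sectional curvature \cite{Hu,Xu4}. Without such assumptions, Chan--Lee--Li \cite[Proposition 4.1]{CLL} deduced the lower bound from \eqref{weighted}, but to our knowledge no finite upper bound was known. Our main result is the optimal one.

\begin{theorem}[Sharp integral bound]\label{main}
If $(M^3,g)$ is complete with $Rc\ge0$ and $\VM>0$, then for every $q\in M$,
\[
8\pi(1-\VM)\le\varliminf_{r\to\infty}\frac1r\int_{B_q(r)}R\le\varlimsup_{r\to\infty}\frac1r\int_{B_q(r)}R\le4\pi\Big(\frac1{\VM}-\VM\Big).
\]
\end{theorem}

The proof passes through an estimate on all balls. For non-negative sectional curvature, an estimate of this form is due to Jiang--Li \cite{JLi}.

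\begin{theorem}[Uniform bound]\label{uniform}
If $(M^3,g)$ is complete with $Rc\ge0$ and $\VM\ge v>0$, then
\[
\int_{B_x(r)}R\le C(v)(1-\VM)\,r,\qquad\forall x\in M,\ r>0.
\]
\end{theorem}

The next result shows that neither constant in Theorem \ref{main} can be improved. It disproves Conjecture \ref{conj} for every volume ratio in $(0,1)$.

\begin{theorem}[Sharpness]\label{examples}
Let $0<V<1$ and $8\pi(1-V)<L_1\le L_2<4\pi(V^{-1}-V)$. There is a complete metric on $\R^3$ with $Rc>0$ and asymptotic volume ratio $V$, for which the lower and upper limits in Theorem \ref{main} are $L_1$ and $L_2$.
\end{theorem}

\begin{remark}
Theorem \ref{uniform} gives the conclusion of Naber's conjecture in dimension three under global hypotheses. We do not treat its local form, nor \eqref{weighted} when $\VM=0$. We also do not decide whether a single metric with $V<1$ attains $4\pi(V^{-1}-V)$.
\end{remark}

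The following heuristic explains the constant. Smooth an edge of cone angle $2\pi\alpha$ by the metric $d\rho^2+f^2dz^2+k^2\rho^2d\vartheta^2$, where $k$ decreases from $1$ to $\alpha$ very slowly in $\log\rho$, and $f=1$ away from the edge. To leading order, $Rc\ge0$ allows $f$ to be as large as $k/\alpha$. The core is then longer than the edge it converges to. The scalar curvature per unit length of the edge becomes $4\pi\int_\alpha^1(k/\alpha)\,dk=2\pi(\alpha^{-1}-\alpha)$ instead of $4\pi(1-\alpha)$. The worst asymptotic cone has two such rays, with $\alpha=\VM$. The weight in \eqref{weighted} cancels the extra length.

The task is therefore to bound $|\nabla b|$ from below at most points for the measure $R\,dV$. At nearly Euclidean scales we show that the gradient loses almost nothing. Along edges we show that its average size, multiplied by the volume ratio, is almost monotone in the scale.

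Several tools come from earlier work. We use Colding's monotonicity formulas \cite{Co}, and the Gauss--Bonnet argument on level sets of \cite{Xu1,CXZ}. Building splitting functions from differences of cone functions, and proving their non-degeneration by summing over scales, are ideas of Cheeger--Jiang--Naber \cite{CJN}; here the estimates must remain effective as the cone angle tends to $2\pi$. Lemma \ref{aval} is a variant of the avalanche principle of Goldstein--Schlag \cite{GS}. Warped metrics with an exponentially small core also appear in the collapsed examples of \cite{HZ}.

Section 2 collects estimates for the Green function. Sections 3 and 4 treat nearly Euclidean scales, and Section 5 treats edges. Theorems \ref{uniform} and \ref{main} are proved in Section 6. Section 7, which is independent of the rest, proves Theorem \ref{examples}.

\section*{Part I. Upper bounds for the integral of curvature}

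In this part all manifolds are complete and three dimensional, with $Rc\ge0$ and $\VM\ge v$. We put $\mu=R\,dV$. Constants $C$ depend only on $v$ unless indicated. The symbol $\Psi(\epsilon)$ denotes a quantity tending to $0$ with $\epsilon$ when the other parameters are fixed. Along sequences we pass to subsequences freely, and often omit the index. We use the Cheng--Yau gradient estimate and the Sobolev--Poincar\'e inequality on balls without comment.

\section{The deficit of the Green function}

Let $G$ be the minimal Green function, normalized by $\Delta G(x,\cdot)=-4\pi\delta_x$. Put $b=b_x=1/G(x,\cdot)$ and $\Omega_x(r)=\{b_x<r\}$. By \cite{LY,Co},
\[
C^{-1}d(x,\cdot)\le b_x\le d(x,\cdot),\qquad|\nabla b_x|\le1 .
\]
The manifold is diffeomorphic to $\R^3$ and the regular level sets of $b_x$ are connected; see \cite{Liu} and \cite[Section 6]{CXZ}. Let
\[
I_{x,r}(f)=\frac1{4\pi r^2}\int_{b_x=r}f|\nabla b_x|
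\]
be the mean of $f$ for the harmonic measure of $\Omega_x(r)$ at $x$. By Green's formula,
\begin{equation}\label{green}
I_{x,r}(f)=f(x)+\int_0^r\frac{dt}{4\pi t^2}\int_{\Omega_x(t)}\Delta f .
\end{equation}
Let $(\nabla^2f)^\circ$ be the trace-free Hessian, and define
\begin{gather*}
Q(f)=|(\nabla^2f)^\circ|^2+Rc(\nabla f,\nabla f),\\
\theta(x,r)=1-I_{x,r}(|\nabla b_x|),\qquad a(x,r)=I_{x,r}(|\nabla b_x|^2)^{1/2}.
\end{gather*}
We call $\theta$ the \emph{deficit}. Note that $Q^{1/2}$ is a seminorm at each point. For compactly supported $\varphi$, Bochner's formula gives
\begin{equation}\label{cacc}
\int\varphi^2Q(f)\le C\int\big(\varphi^2(\Delta f)^2+|\nabla\varphi|^2|\nabla f|^2\big).
\end{equation}
For harmonic $u$, put $\nu_u=Q(u)dV=\frac12\Delta|\nabla u|^2dV$ and $\|u\|_{x,r}^2=I_{x,r}(|\nabla u|^2)$. Then $\|u\|_{x,0}=|\nabla u|(x)$ and
\begin{equation}\label{loss}
\partial_r\|u\|_{x,r}^2=\frac{\nu_u(\Omega_x(r))}{2\pi r^2}\ge0 .
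\end{equation}

The first lemma is a form of the formulas in \cite{Co}.

\begin{lemma}\label{rep}
On $M\setminus\{x\}$, the distribution $\lambda_x=\Delta(|\nabla b|/b)$ is a measure, and
\begin{gather*}
\lambda_x\ge\frac{Q(b^2)}{12b^3|\nabla b|}dV,\qquad|\nabla|\nabla b||^2\le\frac{Q(b^2)}{6b^2},\\
\theta(x,r)=\frac1{4\pi}\int\min\Big\{1,\frac rb\Big\}d\lambda_x,\qquad
1-a(x,r)^2=\frac1{4\pi}\int\min\Big\{1,\frac rb\Big\}\frac{Q(b^2)}{2b^3}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $\Delta b^2=6|\nabla b|^2$, Bochner's formula gives $\Delta(|\nabla b|^2/b)=Q(b^2)/2b^3$. With $\vec n=\nabla b/|\nabla b|$ we have $2b\nabla|\nabla b|=(\nabla^2b^2)^\circ(\vec n)$. Both inequalities follow off the critical set, which has measure zero. The non-negative function $|\nabla b|/b$ vanishes on that set, so it is subharmonic across it.

Thus $P_x=(1-|\nabla b|)/b\ge0$ is superharmonic. It is $o(1/b)$ at $x$ and tends to $0$ at infinity, so
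\begin{equation}\label{riesz}
P_x=\frac1{4\pi}\int G(\cdot,y)\,d\lambda_x(y).
\end{equation}
Now use $I_{x,r}(G(\cdot,y))=\min\{1/r,1/b(y)\}$. The same argument applies to $(1-|\nabla b|^2)/b$.
\end{proof}

So $a$ is non-increasing in $r$, while $\theta$ is non-decreasing and concave with $\theta(x,0)=0$. Define
\[
W(x,r)=\int\min\{b/r,r/b\}\,d\lambda_x\le4\pi\theta(x,r).
\]
If $\Lambda^{-1}\le s/r\le\Lambda$, then $W(x,s)\le\Lambda W(x,r)$ and $|\theta(x,s)-\theta(x,r)|\le\Lambda W(x,r)$. Lemma \ref{rep} also gives
\begin{gather}
\sum_{k\ge0}W(x,2^{-k}r)\le C\theta(x,r),\label{sum}\\
r^{-3}\int_{B_x(r)}Q(b^2)+r^{-1}\int_{B_x(r)}|\nabla|\nabla b||^2\le CW(x,r).\label{hess}
\end{gather}

Let $\mathcal C_\alpha$ be the product of $\R$, with coordinate $z$, and the flat cone of angle $2\pi\alpha$. Its \emph{axis} is $\R\times\{\text{vertex}\}$. We use the following standard facts \cite{CC1,CC2,Di,Ho,HP}.
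\begin{enumerate}
\item[(C1)] Every sequence $(M_i,x_i)$ subconverges in the pointed Gromov--Hausdorff sense. Volumes converge. Green functions off the pole, and locally bounded harmonic functions, subconverge locally uniformly and strongly in $W^{1,2}_{loc}$. Hence $\theta$, $a$, $W$ and $\|u\|_{x,r}$ converge for $r>0$.
\item[(C2)] $W(x_i,1)\to0$ if and only if the limit is a metric cone with vertex $x$. In that case $b_x=\alpha d(x,\cdot)$ and $1-\theta=a=\alpha$ in the limit, where $\alpha$ is the volume ratio of the cone. Consequently, on any limit space, $1-\theta(x,r)$ and $a(x,r)$ tend to the volume density at $x$ as $r\to0$, and to the asymptotic volume ratio as $r\to\infty$. If $\theta(x_i,1)\to0$, the limit is $\R^3$.
\item[(C3)] Suppose $u_i$ are harmonic on balls exhausting the limit, $u_i(x_i)=0$, $\|u_i\|_{x_i,1}=1$, and $\nu_{u_i}\to0$ locally. Then the limit splits as $\R\times Y$ and $u_i\to z$. If it is also a cone with vertex $x$, it is some $\mathcal C_\alpha$.
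\end{enumerate}
In particular $1-\theta\ge v$ and $a\ge v$. Also $\Omega_x(r)\subset B_x(2r)$ when $\theta(x,r)$ is small.

The next lemma is a quantitative version of \eqref{weighted}.

\begin{lemma}\label{GB}
We have $\displaystyle\int_0^r\Big|\int_{b_x=t}R-8\pi\theta(x,r)\Big|\,dt\le CrW(x,r)$.
\end{lemma}

\begin{proof}
The second fundamental form of a regular level set is the restriction of $|\nabla b|g/b+(\nabla^2b^2)^\circ/(2b|\nabla b|)$. If $K$ is its Gauss curvature, the Gauss equation gives
\[
R=2K-\frac{2|\nabla b|^2}{b^2}+\frac{2\partial_{\vec n}|\nabla b|}{b}+O\Big(\frac{Q(b^2)}{b^2|\nabla b|^2}\Big).
\]
Let $e(t)$ be the integral of the last fraction over $\{b=t\}$, and let $\chi(t)\le2$ be the Euler characteristic. Then
\[
\int_{b=t}R=4\pi\chi(t)-8\pi(1-\theta(x,t))-8\pi t\,\partial_t\theta(x,t)+O(e(t)).
\]
If $\chi\ne2$, then $\chi\le0$, and $R\ge0$ forces $|\chi|+2v\le Ce$. So $0\le2-\chi\le Ce$ in all cases. By Lemma \ref{rep}, both $\int_0^re$ and $\int_0^rt\,\partial_t\theta\,dt=\int_0^r(\theta(x,r)-\theta(x,t))dt$ are at most $CrW(x,r)$.
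\end{proof}

\begin{lemma}\label{avg}
We have $\fint_{B_x(r)}\theta(y,r)\,dy\le C\theta(x,r)$. If $u$ is harmonic on $B_x(2r)$, then
\begin{equation}\label{wt}
\int_{B_x(r)}|\nabla u|\,d\mu\le Cr\theta(x,r)\sup_{B_x(2r)}|\nabla u|.
\end{equation}
\end{lemma}

\begin{proof}
\step1 By \eqref{riesz}, $\int_{\Omega_x(t)}P_x\le Ct^2\theta(x,t)$. With $d=d(x,\cdot)$ we have $\Delta(d^2-b^2)\le12bP_x$. So \eqref{green} gives $I_{x,t}(d^2-b^2)\le Ct^2\theta(x,t)$.

Let $b_x(y)=t\le r$. By \eqref{riesz}, $P_y\ge\theta(y,r)/Cr$ on a minimal geodesic from $y$ to $x$. Integrating $1-|\nabla b_y|=b_yP_y$ along it, and using $b_y(x)=t$, we get $d(y)-t\ge t^2\theta(y,r)/Cr$. Hence $I_{x,t}(\theta(\cdot,r))\le C(r/t)\theta(x,r)$. By the co-area formula,
\[
\int_{\Omega_x(r)}\theta(\cdot,r)|\nabla b|^2\le Cr^3\theta(x,r).
\]
Since also $\int_{\Omega_x(r)}(1-|\nabla b|^2)\le Cr^3\theta(x,r)$, the first claim follows.

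\step2 For $y\in B_x(r)$, let $\varphi$ be a cut-off function of $b_y/r$, supported in $B_y(r)$ and equal to $1$ near $y$. Differentiating the Green representation of $\varphi\,(u-u(y))$ at $y$ gives
\[
|\nabla u|(y)\le C\sup|\nabla u|\fint_{B_y(r)}|\nabla b_p|(y)\,dp .
\]
By Lemma \ref{GB}, $\int_{B_p(r)}|\nabla b_p|d\mu\le Cr\theta(p,r)$. Fubini's theorem and Step (1) give \eqref{wt}.
\end{proof}

\begin{lemma}\label{poisson}
Let $B$ be a ball of radius $r$, let $p\in M$, and put $c_p=\fint_{3B}|\nabla b_p|^2$. Then $b_p^2=h_p+w_p$, where $\Delta h_p=6c_p$ on $2B$ and
\[
r^{-2}\sup_{2B}|\nabla w_p|^2+\fint_BQ(w_p)\le Cr^2\fint_{3B}|\nabla|\nabla b_p||^2 .
\]
If $p\in B$, then $c_p\ge C^{-1}$, $\sup_B|\nabla h_p|\le Cr$ and $\fint_BQ(h_p)\le CW(p,r)$.
\end{lemma}

\begin{proof}
Let $w_p$ be the Green potential solving $\Delta w_p=6\varphi(|\nabla b_p|^2-c_p)$, where $\varphi$ is a cut-off between $2B$ and $3B$. Since $|\nabla G|\le Cd^{-2}\in L^{6/5}_{loc}$, the $L^6$ Sobolev--Poincar\'e inequality bounds $\nabla w_p$. Then \eqref{cacc} bounds $Q(w_p)$. The last assertions follow from \eqref{hess} and $\int_{\Omega_p(t)}|\nabla b_p|^2=4\pi t^3/3$.
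\end{proof}

\begin{cor}\label{split}
Suppose $\theta(x_i,1)\to0$, and fix $\rho>0$.
\begin{enumerate}
\item[(i)] If $y,y'\in B_x(2)$ and $d(y,y')\ge\rho$, there are harmonic functions $u$ on $B_x(10)$, converging to a linear function of unit slope, with $\nu_u(B_x(10))\le C(\rho)(W(y,1)+W(y',1))$.
\item[(ii)] Every linear function of unit slope is a limit of harmonic functions $u$ with $\nu_u(B_x(10))\le C\theta(x,1)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i) take $u=(h_y/c_y-h_{y'}/c_{y'})/2d(y,y')$. For (ii), use Lemma \ref{avg} to choose three points $y$, in uniformly independent directions from $x$, with $\theta(y,1)\le C\theta(x,1)$. Apply (i) with $y'=x$ and take linear combinations.
\end{proof}

\section{A gap estimate for harmonic functions}

We show that two independent gradients cannot both be preserved up to an error much smaller than the deficit. For a harmonic map $U=(u_1,u_2,u_3)$, put
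\[
H_{jk}=\langle\nabla u_j,\nabla u_k\rangle-\delta_{jk},\qquad J\,dV=du_1\wedge du_2\wedge du_3 .
\]
If $|\nabla U|\le C$, the identity $J^2=\det(\mathrm{Id}+H)$ gives
\begin{equation}\label{jac}
J-1=\tfrac12\tr H+O\big(|H|^2+(J-1)^2\big).
\end{equation}
When $U$ is close to an isometry, we orient $M$ so that the mean of $J$ is close to $1$.

\begin{lemma}\label{degree}
Suppose $\theta(x_i,1)\to0$, and harmonic maps $U:B_x(3)\to\R^3$ converge to an isometry. Then for large $i$,
\[
\theta(x,1)\le C\epsilon^2,\qquad\text{where }\epsilon^2=W(x,1)+\sum_j\nu_{u_j}(B_x(2)).
\]
\end{lemma}

\begin{proof}
\step1 Note that $\epsilon\to0$ by (C1). After a linear change tending to the identity, $I_{x,1}(H)=0$. Put $c=1-\theta(x,1)$ and $e=|\nabla b|/c-1$. By \eqref{green} and the properties of $W$,
\begin{equation}\label{means}
I_{x,t}(H)=O(\epsilon^2),\qquad I_{x,t}(e)=O(\epsilon^2),\qquad\tfrac14\le t\le1 .
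\end{equation}
By the Poincar\'e inequality, $H$, $e$ and $J-1$ are $O(\epsilon)$ in $L^2(B_x(2))$.

Let $s=b^2/c^2$ and $w=|U|^2-s$. By \eqref{hess}, $\nabla^2w=O(\epsilon)$ in $L^2$. So each $\langle\nabla w,\nabla u_j\rangle$ is constant up to $O(\epsilon)$ in $L^2$, and translating $U$ removes these constants. Since $|\nabla w|^2\le C\sum_j\langle\nabla w,\nabla u_j\rangle^2+C|H|^2$, the function $w$ is constant up to $O(\epsilon)$ in $L^2$. Passing to the limit $\R^3$ shows that $w\to0$ uniformly.

We have $\Delta w=2\tr H-12e-6e^2$. The measure $d\tilde V=(1+e)^2dV$ satisfies $\int f\,d\tilde V=4\pi c^{-2}\int t^2I_{x,t}(f)dt$. Hence \eqref{means} gives $\int_{1/4<b<t}\Delta w=O(\epsilon^2)$. By \eqref{green} there are constants $w_0\to0$ and $w_1$ with
\[
I_{x,t}(w)=w_0+w_1/t+O(\epsilon^2)\quad(\tfrac14\le t\le1),\qquad\|w-w_0\|_{L^2}=O(\epsilon).
\]

\step2 Fix $\psi\in C_c^\infty(\frac14,\frac12)$. For large $i$, the map $U$ has degree one over the ball of radius $0.9$. By \eqref{jac}, $J\,dV=(1+\frac12\tr H-2e)d\tilde V$ up to total mass $O(\epsilon^2)$. Taylor's formula and \eqref{means} give
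\begin{align*}
\int_{\R^3}\psi(|\xi|^2-w_0)\,d\xi&=\int\psi(s+w-w_0)J\,dV\\
&=\int\psi(s)\,d\tilde V+\int\psi'(s)(w-w_0)\,d\tilde V+O(\epsilon^2).
\end{align*}
The distribution of $s$ under $\tilde V$ is $2\pi c\sqrt s\,ds$. Therefore the contribution of $w_1$ is a multiple of $\int\psi'(s)ds=0$, and
\[
\int\psi(s)\big(\sqrt{s+w_0}-c\sqrt s\big)ds=O(\epsilon^2).
\]
Choosing $\psi$ with $\int\psi\sqrt s=0\ne\int\psi/\sqrt s$ gives $w_0=O(\epsilon^2)$. Then choosing $\psi\ge0$ gives $1-c=O(\epsilon^2)$.
\end{proof}

Let $\mathcal H_{x,r}$ be the space of functions harmonic near $\overline{\Omega_x(r)}$, modulo constants, with the inner product norm $\|\cdot\|_{x,r}$. By \eqref{loss}, restriction to a smaller radius is a contraction. Write $\|u_1\wedge u_2\|_{x,r}$ for the area spanned by two vectors.

\begin{prop}\label{gap}
There is $\delta_0>0$ such that, if $\theta(x,r)\le\delta_0$ and $W(x,r)\le\delta_0\theta(x,r)$, then
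\[
\|u_1\wedge u_2\|_{x,r/2}\le(1-\delta_0\theta(x,r))\,\|u_1\wedge u_2\|_{x,r},\qquad\forall u_1,u_2\in\mathcal H_{x,r}.
\]
\end{prop}

\begin{proof}
\step1 Otherwise there is a sequence with $r=1$, $0<\theta:=\theta(x,1)\to0$, $W(x,1)=o(\theta)$, and orthonormal $u_1,u_2$ such that $1-\|u_j\|_{x,1/2}=o(\theta)$. By \eqref{loss}, $\nu_{u_j}(B_x(\frac12))=o(\theta)$. So $u_1,u_2$ converge to orthonormal linear functions. By Corollary \ref{split}, complete them to a map $U$ converging to an isometry, with $U(x)=0$ and $\nu_{u_3}(B_x(1))\le C\theta$.

Put $S=\frac12\Delta H$. On $B_x(\frac12)$ the entry $S_{33}\ge0$ has mass $O(\theta)$. By Cauchy--Schwarz, all other entries have mass $o(\theta)$. On this ball, $H$ is the sum of a harmonic matrix $H^0$ and a Green potential. The potential is $O(\theta)$ in $L^2$, because $G\in L^2_{loc}$. The Poincar\'e inequality and the gradient estimate give $|\nabla H^0|\le C\sqrt\theta$ on $B_x(\frac18)$. After a triangular change of $U$, which preserves these bounds, $H^0(x)=0$.

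We have $|J-1|\le C|H|$ where $J\ge0$. The set $\{J<0\}$ has volume $O(\theta^3)$ by the Sobolev--Poincar\'e inequality. Thus for small $s$,
\begin{equation}\label{quad}
\int_{B_x(s)}\big(|H|^2+(J-1)^2\big)\le C(s^5\theta+\theta^2).
\end{equation}

\step2 Let $\varphi$ be supported in $\{|\xi|<s\}\subset\R^3$. Harmonicity gives $\int\partial_j\varphi(U)(\delta_{jk}+H_{jk})=0$, and Stokes' theorem gives $\int\partial_k\varphi(U)J=0$. Subtracting, and using \eqref{jac} and \eqref{quad},
\[
\Big|\int\partial_j\varphi(U)\big(H_{jk}-\tfrac12\tr H\,\delta_{jk}\big)\Big|\le C\sup|\nabla\varphi|\,(s^5\theta+\theta^2).
\]
Let $X$ be a vector field with the same support. Integrate by parts using $\Delta(f(U))=\partial_l\partial_mf(U)(\delta_{lm}+H_{lm})$, and apply the last estimate to $\varphi=\Delta_{\R^3}X_k$. We obtain an approximate Bianchi identity,
\[
\Big|\int\partial_jX_k(U)\big(S_{jk}-\tfrac12\tr S\,\delta_{jk}\big)\Big|\le C\sup|\nabla^3X|\,(s^5\theta+\theta^2).
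\]

Let $\tau$ be the weak limit of $\theta^{-1}U_*(S_{33}dV)$. Take $X=(-\xi_1,-\xi_2,\xi_3)\psi(\xi/s)$, with $\psi$ a fixed bump function. The limiting inequality reads
\[
\Big|\frac d{ds}\Big(s^{-3}\int\psi(\xi/s)\,d\tau\Big)\Big|\le\frac Cs .
\]
Hence $\tau(\{|\xi|\le s\})\le Cs^3|\log s|\le Cs^2$. Lemma \ref{degree} at a fixed small scale $s$ now gives $\theta(x,s)\le(Cs+o(1))\theta$. But $W(x,1)=o(\theta)$ implies $\theta(x,s)=(1-o(1))\theta$, a contradiction.
\end{proof}

\section{Scales with small deficit}

Fix $x$, and write $r_k=2^{-k}$, $\theta_k=\theta(x,r_k)$ and $\|\cdot\|_k=\|\cdot\|_{x,r_k}$, with $r_\infty=0$. Call $k$ \emph{pinched} if $W(x,r_k)\le\delta_0\theta_k$. By \eqref{sum},
\begin{equation}\label{unp}
\sum_{k\ge k_0,\ k\text{ not pinched}}\theta_k\le C\theta_{k_0}.
\end{equation}
When $\theta(y,r)$ is small, Lemma \ref{GB} gives
\begin{equation}\label{lower}
r\theta(y,r)\le\mu(B_y(2r))+CrW(y,r).
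\end{equation}
We decrease $\delta_0$ so that $C\delta_0\le\frac12$ in \eqref{lower}, and set $L=5/\delta_0$.

Call $\sum_{k\le j<l}\theta_j$ the \emph{time} from $k$ to $l$. Let $k^+\le\infty$ be the last index at time at most $5L$ from $k$. Define
\[
\ell_k(u)=1-\frac{\|u\|_{k^+}^2}{\|u\|_k^2},\qquad\ell_k=\inf_{0\ne u\in\mathcal H_{x,r_k}}\ell_k(u),\qquad
E_\epsilon(x)=\sum_{\substack{k\ge10\text{ pinched}\\ \theta_k\le\epsilon}}\theta_k\ell_k .
\]

\begin{lemma}\label{aval}
If $\epsilon$ is small, $k_0\ge10$, $\theta_{k_0}\le\epsilon$ and $\|u\|_{k_0}=1$, then
\[
1-|\nabla u|^2(x)\le C\big(\ell_{k_0}(u)+E_\epsilon(x)\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell_{k_0}(u)+E_\epsilon(x)$ is small and that $k_0^+<\infty$. For each $m\ge1$ such that the total time after $k_0$ is at least $(2m+1)L$, consider the indices whose time from $k_0$ lies in $[2mL,(2m+1)L)$. By \eqref{unp} we can choose one of them, $k_m$, and a unit vector $f_m\in\mathcal H_{x,r_{k_m}}$, so that $e_m=\ell_{k_m}(f_m)^{1/2}$ satisfies $\sum_{m\ge1}e_m^2\le CE_\epsilon(x)$, up to an arbitrarily small error. Put $f_0=u$ and $e_0=\ell_{k_0}(u)^{1/2}$. Note that $k_{m+2}\le k_m^+$.

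Let $T_m$ be the restriction from $k_m$ to $k_{m+1}$, and let $q_m(w)=(\|w\|^2-\|T_mw\|^2)^{1/2}$. This is a seminorm coming from a quadratic form, and $q_m(f_m)\le e_m$. By Proposition \ref{gap} and \eqref{unp}, $T_m$ multiplies areas by at most $\frac1{10}$. If $w\perp f_m$, Cauchy--Schwarz for $q_m$ gives $|\langle T_mf_m,T_mw\rangle|\le e_m\|w\|$. The area bound then gives $\|T_mw\|\le\frac14\|w\|$. Consequently, for any $w$ with $\|w\|\le1$,
\[
\dist(w,\R f_m)\le2(q_m(w)+e_m),\qquad q_m(w)\le\dist(w,\R f_m)+e_m .
\]

Let $d_m$ be the distance from $u$ to $\R f_m$ in $\mathcal H_{x,r_{k_m}}$, so $d_0=0$. Since $q_{m+1}(T_mf_m)\le e_m$, we get
\[
d_{m+1}\le\tfrac14d_m+2(e_m+e_{m+1})
\]
whenever $k_{m+2}$ is defined. Hence $\sum d_m^2\le C\sum e_m^2$. The decrease of $\|u\|^2$ from $k_m$ to $k_{m+1}$ is at most $(d_m+e_m)^2$. If $k_{m+1}$ is the last chosen index, then $k_m^+=\infty$, and the same bound holds for the decrease from $k_m$ to $\infty$. Summing proves the lemma.
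\end{proof}

\begin{lemma}\label{carl}
Let $A\ge1$. Assume $\mu(B_y(s))\le As\theta(y,s)$ whenever $y\in B_o(2)$, $s\le\frac12$ and $\theta(y,s)\le1/A$. Then, for small $\epsilon$ and with $\Psi$ depending on $A$,
\[
\int_{B_o(1)}E_\epsilon\,d\mu\le\Psi(\epsilon)\,\mu(B_o(2)).
\]
\end{lemma}

\begin{proof}
Here constants may depend on $A$. Fix $k\ge10$ and $r=r_k$. Let $F$ be the set of points of $B_o(1)$ for which $k$ is pinched and $0<\theta_k\le\epsilon$. For $p\in F$ put
\[
\bar\theta=\theta(p,r),\qquad\bar W=\frac1{r\bar\theta}\int_{B_p(2r)}W(y,r)\,d\mu(y).
\]
By (C2), $\theta(\cdot,10r)\le\Psi(\epsilon)$ on $B_p(10r)$. So \eqref{lower} and the hypothesis give
\begin{equation}\label{comp}
\mu(B_p(2r))\ge\tfrac12r\bar\theta,\qquad\theta(y,r)\le C\bar\theta+CW(y,r)\quad\text{on }B_p(2r).
\end{equation}
They also give $\theta(\cdot,r)\le C\bar\theta$ on $F\cap B_p(r)$.

\step1 There is a harmonic $u$ on $B_p(10r)$ with $\nu_u(B_p(10r))\le Cr\bar W$ and $\|u\|_{x,r}\ge\frac12$ for all $x\in B_p(r)$.

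If $\bar W\ge\bar\theta$, use Corollary \ref{split}(ii). Otherwise let $Y=\{y\in B_p(2r):W(y,r)\le4\bar W\}$. By \eqref{comp}, $\mu(Y)\ge r\bar\theta/4$, while $\mu(B_y(\rho r))\le C\rho r\bar\theta$ for $y\in Y$ and $\rho\le1$. So $Y$ contains two points at distance at least $r/C$, and Corollary \ref{split}(i) applies.

\step2 For $x\in F\cap B_p(r)$, \eqref{loss} gives
\[
\ell_k(x)\le C\sum_{k\le j<k^+(x)}r_j^{-1}\nu_u(B_x(2r_j)).
\]
Fix $y$, and let $F_j=\{x\in F\cap B_p(r):d(x,y)<2r_j,\ j<k^+(x)\}$. If $x'\in F_l$, then $F_j\subset B_{x'}(4r_j)$ for $j\le l$. Therefore
\[
\sum_{k\le j\le l}r_j^{-1}\mu(F_j)\le C\sum_{k\le j\le l}\theta(x',r_j)\le CL .
\]
By Fubini's theorem,
\[
\int_{F\cap B_p(r)}\theta_k\ell_k\,d\mu\le C\bar\theta r\bar W=C\int_{B_p(2r)}W(y,r)\,d\mu(y).
\]
Sum over a maximal $r$-separated subset of $F$, and then over $k$. Only pairs $(y,k)$ with $\theta(y,r_k)\le\Psi(\epsilon)$ occur, so \eqref{sum} finishes the proof.
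\end{proof}

We will use Vitali's covering lemma in the following form. For any measure $\nu$ and $t>0$,
\begin{equation}\label{vit}
\mu\big\{x\in B_o(1):\nu(B_x(s))>t\mu(B_x(5s))\text{ for some }s\le\tfrac1{10}\big\}\le t^{-1}\nu(B_o(2)).
\end{equation}

\begin{prop}\label{epsreg}
There are $\epsilon_0,A_0>0$ such that $\theta(x,r)\le\epsilon_0$ implies $\mu(B_x(r))\le A_0r\theta(x,r)$.
\end{prop}

\begin{proof}
\step1 Fix $A_0\ge1$, and suppose there are violating balls with $\theta(x_i,r_i)\to0$. If $B_x(r)$ is violating, and some violating ball has center in $B_x(3r)$ and radius at most $r/2$, pass to that ball. This process stops, because locally $\mu(B_y(s))=O(s^3)$, while $\theta(y,s)\ge s\theta(y,1)>0$ for $s\le1$ on a non-flat $M$. After rescaling, we have points $o$ with $\theta:=\theta(o,1)\to0$ and
\[
\mu(B_o(1))>A_0\theta,\qquad\mu(B_y(s))\le A_0s\theta(y,s)\quad\text{for }y\in B_o(3),\ s\le\tfrac12 .
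\]

Covering $B_o(2)$ by balls whose centers are chosen with Lemma \ref{avg}, we get $\mu(B_o(2))\le CA_0\theta$. Take $\epsilon_i\to0$ bounding $\theta(\cdot,1)$ on $B_o(1)$. By Lemma \ref{carl}, $E_{\epsilon_i}\to0$ uniformly on $B_o(1)$ outside a set of measure $o(\theta)$.

Let $u_1,u_2,u_3$ be given by Corollary \ref{split}(ii) and converge to orthonormal coordinates. Apply \eqref{vit} to $\sum_j\nu_{u_j}$ with $t=1$. Outside a further set of measure $C\theta$, \eqref{loss} gives
\begin{equation}\label{rate}
\|u_j\|_k^2-\|u_j\|_{k+1}^2\le CA_0\theta_k,\qquad k\ge10 .
\end{equation}

\step2 We claim that $\sum_j|\nabla u_j|(x)\ge\frac12$ at all remaining points, for large $i$. Let $\eta_i\to0$ so slowly that $\epsilon_i$ and $E_{\epsilon_i}(x)$ are $o(\eta_i)$. If the total time after the index $10$ is at most $\eta_i$, the claim follows from \eqref{rate}.

Otherwise, by \eqref{unp}, there are $k$ within time $\eta_i$ and a unit vector $f\in\mathcal H_{x,r_k}$ with $\ell_k(f)\to0$. Rescale $r_k$ to $1$. By \eqref{loss} and \eqref{rate}, $f$ converges to a linear function of unit slope, and the $u_j$ converge to orthonormal coordinates. So a combination $u=\sum\xi_ju_j$ with $|\xi|=1$ satisfies $\|u-f\|_{k+1}\to0$. Thus $\|u\|_{k^+}\to1$. Since $k^+\ge10^+$, we have $\ell_{10}(u)\to0$, and Lemma \ref{aval} proves the claim.

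By \eqref{wt}, the remaining points have measure at most $C\theta$. Altogether $A_0\le C+o(1)$ with $C$ independent of $A_0$. This is false if $A_0$ is large.
\end{proof}

\begin{cor}\label{small}
Fix $\Lambda$. Let $u_i$ be harmonic on $B_{o_i}(2)$ with $\nu_{u_i}\le\nu_i+\Lambda\,dV$, where the measures $\nu_i$ have total mass tending to $0$. For small $\epsilon$, the following holds for $x\in B_o(1)$ outside a set of $\mu$-measure $\Psi(\epsilon)\mu(B_o(2))+o(1)$. If $r_k\le\epsilon$, $\theta_k\le\epsilon$ and $\|u\|_k\ge1/\Lambda$, then
\[
|\nabla u|(x)\ge(1-\Psi(\epsilon))\|u\|_k .
\]
\end{cor}

\begin{proof}
By Proposition \ref{epsreg}, Lemma \ref{carl} applies, so we may assume $E_\epsilon(x)\le\Psi(\epsilon)$. By \eqref{vit} with $t=\epsilon$, we may also assume $\|u\|_j^2-\|u\|_{j+1}^2\le C\epsilon\theta_j+C\Lambda r_j^2$ for $j\ge k$. Then $\ell_k(u)\le\Psi(\epsilon)$, and Lemma \ref{aval} applies.
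\end{proof}

\begin{cor}\label{flat}
The measures $\mu_i$ tend to $0$ locally on any open subset of a limit space which is locally isometric to $\R^3$.
\end{cor}

\begin{proof}
After rescaling, assume the limit of $B_o(4)$ is a Euclidean ball. By (C2) and Dini's theorem, for each $\epsilon$ there is $r_k\le\epsilon$ such that $\theta(\cdot,r_k)\le\epsilon$ on $B_o(2)$ for large $i$. In particular $\mu_i(B_o(2))$ is bounded, by Proposition \ref{epsreg}.

Take harmonic functions $u_1,u_2,u_3$ converging to the coordinates on $B_o(3)$. By (C1), $\nu_{u_j}(B_o(2))\to0$. By (C1) and \eqref{loss}, $H\le o(1)$ as a matrix on $B_o(1)$. By Corollary \ref{small}, $\tr H\ge-\Psi(\epsilon)-o(1)$ outside a set of measure $\Psi(\epsilon)+o(1)$. Where both hold, $R\le2\sum_jQ(u_j)$. Hence $\varlimsup\mu_i(B_o(1))\le\Psi(\epsilon)$ for every small $\epsilon$.
\end{proof}

\section{Monotonicity along edges}

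\begin{lemma}\label{edge}
If $M_i\to\mathcal C_\alpha$ and harmonic functions $u_i$ converge to $z$, then $|\nabla u_i|\mu_i$ converges weakly to $4\pi(1-\alpha)$ times the length measure of the axis.
\end{lemma}

\begin{proof}
By Corollary \ref{flat} and \eqref{wt}, any limit has the form $f(z)dz$ on the axis, with $f$ bounded. Let $p_i$ converge to the point $z_0$ of the axis. On a ball of small radius $s$ about another axis point, $G(p_i,\cdot)$ differs from a multiple of $u_i$ by a harmonic function with gradient $O(s)+o(1)$. By \eqref{wt}, this difference contributes $O(s^2)$ on the ball. Covering by such balls and letting $s\to0$, we get $|\nabla b_{p_i}|\mu_i\to\alpha f(z)dz$ away from $z_0$.

In the limit, $b_p=\alpha|z-z_0|$ on the axis. So Lemma \ref{GB} gives $f(z_0+t)+f(z_0-t)=8\pi(1-\alpha)$ for almost every $t$. As $z_0$ is arbitrary, $f=4\pi(1-\alpha)$.
\end{proof}

\begin{cor}\label{add}
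\begin{enumerate}
\item[(i)] In the situation of (C3), let $\alpha$ be the asymptotic volume ratio of $\R\times Y$, and let $\alpha_c$ be the volume densities at distinct points of $\{0\}\times Y$. Then $\sum_c(1-\alpha_c)\le1-\alpha$.
\item[(ii)] If a limit is a cone with volume ratio $\alpha$, and $\alpha_c$ are the volume densities along distinct open rays, then $\sum_c(1-\alpha_c)\le2(1-\alpha)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), let $\sigma=\lim|\nabla u_i|\mu_i$. The tangent cones along the lines are $\mathcal C_{\alpha_c}$, and the asymptotic cone is $\mathcal C_\alpha$. Apply Lemma \ref{edge} to diagonal sequences. It shows that $\sigma$ has linear density $4\pi(1-\alpha_c)$ on each line, and that $\sigma(B_x(s))/2s\to4\pi(1-\alpha)$ as $s\to\infty$.

In (ii), let $b$ have its pole converging to the vertex. The same argument, applied to $1/b$, shows that $\lim|\nabla b|\mu_i$ has density $4\pi(1-\alpha_c)$ on each ray with respect to $db$. Its total density is $8\pi(1-\alpha)$ by Lemma \ref{GB}.
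\end{proof}

The coefficient of the main term in the next lemma is what produces the sharp constant. Fix $C_0$ such that $B_x(C_0)$ always contains the unit neighborhood of $\Omega_x(2)$.

\begin{lemma}\label{one}
Given $\epsilon,\eta\in(0,1)$, there is $C_1$ such that for every sufficiently small $\gamma>0$ there is $\delta>0$ with the following property. Suppose $\theta(x,1)\ge\epsilon$ and $W(x,1)\le\delta$. Let $u$ be harmonic on $B_x(1/\delta)$, with $\|u\|_{x,1}=1$ and $\nu_u(B_x(1/\delta))\le\delta$. Put $b=b_x$, $\mathcal S=\{1\le b<2\}$ and $B=B_x(C_0)$. Then
\begin{align*}
\int_{\mathcal S}\frac{Q(u)}b\le{}&(1+\eta)\int_{\mathcal S}\frac{Q(b^2)}{4a(x,1)^2b^3}+\eta\big(W(x,1)+\nu_u(B)\big)\\
&+\nu_u\{y\in B:W(y,1)>\delta\}+C_1\gamma^2\int_BW(y,\gamma)|\nabla u|\,d\mu(y).
\end{align*}
\end{lemma}

\begin{proof}
\step1 Fix $\gamma$ and take a sequence with $\delta_i\to0$. It suffices to prove the inequality for large $i$. By (C2) and (C3), $M_i\to\mathcal C_\alpha$ with $\alpha\le1-\epsilon$, and $u-u(x)\to z$. We only need to estimate the integral over
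\[
T=\{y\in\mathcal S:W(y,1)\le\delta_i\}.
\]
By (C2), this set accumulates only on the axis. Cover it by balls $D$ of radius $\gamma$, whose centers converge to axis points, such that the balls $6D$ have bounded overlap.

Fix such a ball, with limiting center $z_0$. By Lemma \ref{edge} there is $p\in D$ with
\begin{equation}\label{pick}
W(p,\gamma)\le\frac C{\epsilon\gamma}\int_DW(y,\gamma)|\nabla u|\,d\mu(y).
\end{equation}
Apply Lemma \ref{poisson} on $2D$ to the poles $x$ and $p$. Then $c_x\to\alpha^2$, $\sup_{2D}|\nabla w_x|\to0$, and
\begin{equation}\label{errs}
\int_{2D}Q(w_x)\le C\gamma^2\int_{6D}Q(b^2),\qquad\int_{2D}Q(h_p)\le C\gamma^3W(p,\gamma).
\end{equation}
The function
\[
f=\frac1{2z_0}\Big(\frac{h_x}{c_x}-\frac{h_p}{c_p}\Big)-u
\]
is harmonic. Since $b^2/c_x\to d(x,\cdot)^2$, we have $\fint_{2D}|\nabla f|^2\le C\gamma^2$ for large $i$.

\step2 Write $f=\kappa u+f'$ with $\int_{2D}\langle\nabla f',\nabla u\rangle=0$, so that $|\kappa|\le C\gamma$. We claim that $\int_{2D}|\nabla f'|^2=O(\nu_{f'}(2D))$ along the sequence. Otherwise, after normalization, $f'$ converges to a function whose gradient is a unit parallel field off the axis, orthogonal to $\partial_z$. The holonomy around the axis is rotation by $2\pi\alpha$, so there is no such field.

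A line has zero capacity in $\mathcal C_\alpha$. So there are cut-off functions $\varphi_i$, supported in $\frac32D$ and equal to $1$ on $T\cap D$, with $\int|\nabla\varphi_i|^2\to0$. By \eqref{cacc} and the gradient estimate, $\nu_{f'}(T\cap D)=o(1)\nu_{f'}(2D)$. Hence
\begin{equation}\label{noconc}
\nu_f(T\cap D)\le C\gamma^2\nu_u(D)+o(1)\Big(\nu_u(2D)+\int_{6D}Q(b^2)+\gamma^3W(p,\gamma)\Big).
\end{equation}

\step3 On $D$ we have $c_x|z_0|=(1+O(\gamma)+o(1))\,a(x,1)\,b$. For small $\gamma$, the triangle inequality for $Q^{1/2}$ gives
\[
Q(u)\le(1+\eta)\frac{Q(b^2)}{4a(x,1)^2b^2}+\frac C\eta\big(Q(w_x)+Q(h_p)+Q(f)\big)\quad\text{on }D .
\]
Partition $T$ among the balls $D$, divide by $b\ge1$, and integrate. If $\gamma\le\eta/C$, the result follows from \eqref{pick}, \eqref{errs}, \eqref{noconc} and \eqref{hess}.
\end{proof}

Now let $(M_i,q_i)$ converge to a cone with vertex $q$ and volume ratio $\alpha_0$. Put $b=b_{q_i}$ and $u=1/b$. For fixed $0<t_1<t_2$, let $\mathcal A_i=\{t_1<b<t_2\}$. For $x\in\mathcal A_i$ and small $r$, define
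\[
N(x,r)=\alpha_0^{-1}b(x)^2\|u\|_{x,r}.
\]
This is non-decreasing in $r$, and $N(x,0)=|\nabla b|(x)/\alpha_0$. By (C1), uniformly on $\mathcal A_i$,
\begin{equation}\label{top}
N(x,r)=1+O(r)+o(1)\qquad\text{for each fixed small }r>0 .
\end{equation}

\begin{prop}\label{mono}
Let $A_i\ge1$. Assume $\mu_i(B_y(s))\le A_is$ whenever $\dist(y,\mathcal A_i)\le s_0$ and $s\le s_0$, for a fixed $s_0>0$. Then there are sets $Z_i\subset\mathcal A_i$ with $\mu_i(\mathcal A_i\setminus Z_i)=o(A_i)$ such that, for all $x_i\in Z_i$ and $0\le s_i\le s_i'\to0$,
\begin{equation}\label{aN}
(aN)(x_i,s_i)\ge(1-o(1))\,(aN)(x_i,s_i'),\qquad\nu_u(B_{x_i}(s_i'))=o(s_i').
\end{equation}
In particular, $N(\cdot,0)\ge\alpha_0-o(1)$ on $Z_i$.
\end{prop}

\begin{proof}
Here constants may depend on $t_1,t_2,s_0$. Near $\mathcal A_i$ we have $\nu_u\le\nu_i+C\,dV$, where $\nu_i=CQ(b^2)dV$ has mass $o(1)$ by \eqref{hess}.

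\step1 Fix small $\epsilon$ and $\eta$. Choose $\gamma$ and $\delta$ as in Lemma \ref{one}, with $C_1\gamma^2\le\eta^2$. Decreasing $\delta$, we may assume by (C2) that $W(x,r)\le\delta$ implies $a(x,\eta r)\le(1+\eta)a(x,r)$. Next choose $\zeta$ small in terms of all these. Finally choose a dyadic $\bar r\le\epsilon$, smaller still. Define
\begin{align*}
Y_0(x)&=\sup_{s\le\bar r/\delta}s^{-1}\nu_u(B_x(s)),\\
Y_1(x)&=\sum_{r_k\le\bar r}r_k^{-1}\nu_u\{y\in B_x(C_0r_k):W(y,r_k)>\delta\},\\
Y_2(x)&=C_1\gamma^2\sum_{r_k\le\bar r}r_k^{-1}\int_{B_x(C_0r_k)}W(y,\gamma r_k)|\nabla u|\,d\mu(y).
\end{align*}
The term $C\,dV$ contributes at most $C(\bar r/\delta)^2$ to $Y_0$ and $Y_1$. By Vitali's lemma, the contribution of $\nu_i$ to $Y_0$ exceeds $\zeta/2$ only on a set of measure $o(A_i)$.

By \eqref{sum}, each $y$ has at most $C/\delta$ indices with $W(y,r_k)>\delta$. So by Fubini's theorem, the contribution of $\nu_i$ to $Y_1$ has $\mu$-integral $o(A_i)$. Likewise, \eqref{sum} and Lemma \ref{GB} give $\int_{\mathcal A_i}Y_2\,d\mu\le C\eta^2A_i$. For large $i$, outside a set of measure $C\eta A_i$, we thus have
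\[
Y_0\le\zeta,\qquad Y_1\le\eta,\qquad Y_2\le\eta .
\]

\step2 Fix such an $x$, and omit it from the notation. Let $r<r'\le\bar r$, with $\theta(r)\ge\epsilon$ and $N(r)\ge v/4$. By \eqref{loss} and Lemma \ref{rep},
\begin{align}
\log\frac{N(r')}{N(r)}&\le\frac1{4\pi}\int_{r\le b_x<r'}\frac{Q(u)}{b_x\|u\|_{x,b_x}^2}+C\zeta,\label{upN}\\
\log\frac{a(r)}{a(r')}&\ge\frac1{4\pi}\int_{r\le b_x<r'}\frac{Q(b_x^2)}{4b_x^4}\int_r^{b_x}\frac{dt}{a(t)^2}.\label{lowa}
\end{align}
Split the domain into shells $\{r_k\le b_x<2r_k\}$. Discard those with $W(x,r_k)>\delta$, or $\eta r_k<r$, or $2r_k>r'$. There are at most $C(\delta^{-1}+|\log\eta|)$ of them, and each contributes at most $C\zeta$ to \eqref{upN}.

On each remaining shell, the inner integral in \eqref{lowa} is at least $(1-3\eta)b_x/a(r_k)^2$. Moreover Lemma \ref{one} applies at scale $r_k$ to $u/\|u\|_{x,r_k}$. The sums of $W(x,r_k)$ and of $r_k^{-1}\nu_u(B_x(C_0r_k))$ are bounded, by \eqref{sum} and \eqref{loss}. The other errors add up to at most $C(Y_1+Y_2)$. Since $v\le a\le1$, we conclude that
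\begin{equation}\label{almost}
\log\frac{N(r')}{N(r)}\le\log\frac{a(r)}{a(r')}+C\eta .
\end{equation}
Taking $r'=\bar r$ gives $N(r)\ge v/2$. By continuity, the assumption $N(r)\ge v/4$ can be dropped.

\step3 Let $r_k$ be the largest dyadic scale not exceeding $\bar r$ with $\theta(r_k)\le\epsilon$. Step (2) covers the scales between $2r_k$ and $\bar r$. Between $r_k$ and $2r_k$, the function $N^2$ changes by $O(\zeta)$. Below $r_k$, apply Corollary \ref{small} on a fixed finite cover of $\mathcal A_i$, and use the monotonicity of $a$. After removing a set of measure $\Psi(\epsilon)A_i+o(1)$, we obtain \eqref{almost} for all $0\le r<r'\le\bar r$, with error $C\eta+\Psi(\epsilon)$.

Finally let $\epsilon,\eta,\zeta,\bar r$ tend to $0$ sufficiently slowly with $i$. The scales between $\bar r$ and $s_i'$ are covered by \eqref{top} and by $\nu_u\le\nu_i+C\,dV$. This proves \eqref{aN}. For the last assertion take $s_i=0$ and $s_i'\to0$ slowly. Then $N(x_i,s_i')\to1$, and $a(x_i,s_i')\ge\alpha_0-o(1)$ by (C2).
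\end{proof}

\section{Integral bounds for scalar curvature}

\begin{proof}[Proof of Theorem \ref{uniform}]
By Proposition \ref{epsreg} and $\theta\le1-\VM$, it suffices to prove $\mu(B_x(r))\le Cr$. Suppose this fails. Among all limits of sequences with $\mu_i(B_{x_i}(1))\to\infty$, take one with the largest asymptotic volume ratio $\alpha_0$. It exists by a diagonal argument and the Bishop--Gromov theorem.

Repeat the selection in the proof of Proposition \ref{epsreg} for the ratio $\mu(B_x(r))/r$, and rescale. We obtain
\[
A_i=\mu_i(B_{x_i}(1))\to\infty,\qquad\mu_i(B_y(s))\le A_is\quad\text{for }y\in B_{x_i}(3),\ s\le\tfrac12 .
\]
The centers moved a bounded distance and the radii did not increase. So the new limit has asymptotic volume ratio at least $\alpha_0$, hence equal to $\alpha_0$.

The measure $\mu_\infty=\lim\mu_i/A_i$ has no atoms in $B_x(3)$, and its support contains a point $q\in\overline{B_x(1)}$. A tangent cone at $q$ is again a limit of the kind considered above. So the volume density at $q$ is at most $\alpha_0$. By Bishop--Gromov rigidity, the limit is a cone with vertex $q$.

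Apply Proposition \ref{mono} to any small annulus about $q$. By Lemma \ref{GB},
\[
\mu_i(Z_i)\le C\int_{\mathcal A_i}|\nabla b|\,d\mu_i\le C .
\]
Hence $\mu_i(\mathcal A_i)=o(A_i)$. So $\mu_\infty$ vanishes near $q$, a contradiction.
\end{proof}

Now fix $M$ and $q$, with $V=\VM<1$. Let $M_i$ be rescalings of $M$ converging to an asymptotic cone. By Theorem \ref{uniform}, Proposition \ref{mono} applies with $\alpha_0=V$ and bounded $A_i$. Put $\sigma_i=|\nabla b|\mu_i$. By Lemma \ref{GB},
\begin{equation}\label{total}
\sigma_i(\mathcal A_i)\to8\pi(1-V)(t_2-t_1).
\end{equation}

\begin{prop}\label{distr}
For $V<n<1$, let $F_i=\{x\in Z_i:N(x,0)<n\}$. Then
\[
\varlimsup_{i\to\infty}\sigma_i(F_i)\le8\pi\Big(1-\frac Vn\Big)(t_2-t_1).
\]
\end{prop}

\begin{proof}
Fix $n'\in(n,1)$. We prove the bound with $n'$ on the right, and then let $n'\to n$.

\step1 Let $x\in F_i$. By \eqref{top}, $N(x,\cdot)$ takes the value $n'$ at a scale which is $o(1)$. By \eqref{loss} and \eqref{aN}, it changes by $o(1)$ over any bounded number of dyadic scales there. So by \eqref{sum} we can choose $r(x)=o(1)$ such that, uniformly in $x$,
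\[
N(x,r(x))\to n',\qquad W(x,r(x))\to0 .
\]
By \eqref{aN}, $a(x,r(x))\le n/n'+o(1)$. Hence $\theta_x:=1-a(x,r(x))$ is bounded below by a positive constant. At scale $r(x)$ the manifolds subconverge to some $\mathcal C_\alpha$, and $b-b(x)$, rescaled, converges to a linear function of $z$ with slope $\pm Vn'$.

Let $J_x$ be the dyadic interval containing $b(x)$ with $r(x)/2<|J_x|\le r(x)$. Put
\[
K_x=B_x(\Lambda_ir(x))\cap b^{-1}(J_x).
\]
If $\Lambda_i\to\infty$ slowly enough, Lemma \ref{edge} gives $\sigma_i(K_x)\le(1+o(1))4\pi\theta_x|J_x|$, uniformly in $x$.

Select points $x_j\in F_i$ successively, each time taking a point not yet covered by the sets $K_{x_j}$ whose interval is longest. For fixed $i$ the radii $r(x)$ are bounded below, since $N(x,r(x))-N(x,0)$ is. So we get a finite cover of $F_i$. Dyadic intervals which meet are nested. Therefore
\begin{equation}\label{sep}
J_{x_j}\cap J_{x_k}\ne\emptyset,\ j\ne k\quad\Longrightarrow\quad d(x_j,x_k)\ge\tfrac12\Lambda_i\max\{r(x_j),r(x_k)\}.
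\end{equation}
It remains to prove that, uniformly in $t$,
\begin{equation}\label{slice}
\sum_{j:\,t\in J_{x_j}}\theta_{x_j}\le2(1-V/n')+o(1).
\end{equation}
Integrating \eqref{slice} in $t$ then gives the proposition.

\step2 If \eqref{slice} fails along a sequence, it fails for subfamilies of a fixed finite cardinality, because $\theta_x$ is bounded below. Fix such subfamilies, and put $\Phi(y)=(1-y/n')_+$.

We claim the following. Let $S$ be a subset of the family, and let $s_i\to0$ be much larger than $\operatorname{diam}S$ and than all $r(x)$ with $x\in S$. Then for any $x'\in S$,
\begin{equation}\label{tree}
\sum_{x\in S}\theta_x\le\Phi\big((aN)(x',s_i)\big)+o(1).
\end{equation}
For a single point, $\theta_x=\Phi((aN)(x,r(x)))+o(1)$, and \eqref{tree} follows from \eqref{aN}.

For larger $S$ we use induction. Rescale $d_i=\operatorname{diam}S$ to $1$. By \eqref{aN} and (C3) the limit is $\R\times Y$. On it, $N$ has a constant limit $N_*$, and $N_*\ge n'$ by monotonicity. By \eqref{sep}, the points of $S$ converge to points $y_c$ of one slice $\{0\}\times Y$. There are at least two of these; let $\alpha_c$ be their volume densities.

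Apply the induction hypothesis to the points converging to $y_c$, at a scale whose ratio to $d_i$ tends to $0$ slowly. By (C2), their sum is at most $\Phi(\alpha_cN_*)+o(1)$. Since $N_*\ge n'$, the function $\tau\mapsto\Phi((1-\tau)N_*)$ vanishes at $0$. It is also convex and non-decreasing, hence superadditive. Corollary \ref{add}(i) gives
\[
\sum_c\Phi(\alpha_cN_*)\le\Phi(\alpha N_*),
\]
where $\alpha$ is the asymptotic volume ratio of $\R\times Y$. The right side is the limit of $\Phi(aN)$ at a scale whose ratio to $d_i$ tends to $\infty$ slowly. Using \eqref{aN} once more gives \eqref{tree}.

\step3 At the original scale, the family converges to finitely many points on one level set of $b$ in the asymptotic cone. Their volume densities satisfy $\alpha_c\ge V$. Apply \eqref{tree} to each cluster, with $s_i\to0$ slowly. By \eqref{top}, the sum in \eqref{slice} is at most $\sum_c\Phi(\alpha_c)+o(1)$. Convexity and Corollary \ref{add}(ii) give
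\[
\sum_c\Phi(\alpha_c)\le\sum_c\frac{1-\alpha_c}{1-V}\,\Phi(V)\le2\Phi(V).
\]
This proves \eqref{slice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $V=1$, then $M$ is flat. Otherwise we keep the notation above, and recall that $\sigma_i=VN(\cdot,0)\mu_i$.

We have $\mu_i(\mathcal A_i\setminus Z_i)\to0$, and $N(\cdot,0)\ge V-o(1)$ on $Z_i$. Also $1/N\le1+\int_0^1\mathbf 1_{\{N<n\}}n^{-2}dn$. By \eqref{total}, Proposition \ref{distr} and Fatou's lemma,
\begin{align*}
\varlimsup_{i\to\infty}\mu_i(\mathcal A_i)&\le\frac{8\pi(t_2-t_1)}V\Big[1-V+\int_V^1\Big(1-\frac Vn\Big)\frac{dn}{n^2}\Big]\\
&=\frac{t_2-t_1}V\cdot4\pi\Big(\frac1V-V\Big).
\end{align*}
By Theorem \ref{uniform}, $\mu_i\{b\le t_1\}\le Ct_1$. Since $b\to Vd(q,\cdot)$, letting $t_1\to0$ and $t_2\downarrow V$ proves the upper bound.

For the lower bound, which is \cite[Proposition 4.1]{CLL}, note that \eqref{top} gives $N(\cdot,0)\le1+o(1)$ on $\mathcal A_i$. Now use \eqref{total} with $t_1\to0$ and $t_2\uparrow V$.
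\end{proof}

\section*{Part II. Sharpness}

\section{Metrics with excess curvature along a line}

\begin{proof}[Proof of Theorem \ref{examples}]
\step1 Choose $\alpha\in(V,1)$, and define $\tau\in(0,1)$ by $\alpha(1-\tau)^2=V$. On $\R^3$ let $h=-\frac\tau2\log(1+|x|^2)$ and $\hat g=e^{2h}g_{\R^3}$. This metric is complete, and in Euclidean coordinates
\begin{equation}\label{back}
Rc(\hat g)=\frac{4\tau\,\mathrm{Id}+\tau(2-\tau)(|x|^2\mathrm{Id}-x\otimes x)}{(1+|x|^2)^2}\ge\frac{4\tau\,\mathrm{Id}}{(1+|x|^2)^2}.
\end{equation}
Writing $\hat g=dr^2+w(r)^2g_{\mathbb S^2}$, we have $w'\to1-\tau$. So its volume ratio is $(1-\tau)^2$, and its normalized scalar curvature integral tends to $8\pi(1-(1-\tau)^2)$.

Use cylindrical coordinates $(\rho,z,\vartheta)$. Let $m(z)$ be smooth, with values in a compact subset of $(0,1)$ and with bounded first and second derivatives. Let $\chi(\rho)$ be a cut-off function, equal to $1$ for $\rho\le\frac14$ and to $0$ for $\rho\ge\frac12$. For a small $\beta_0>0$ put
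\begin{gather*}
\beta(z)=\beta_0(1+z^2)^{-3},\qquad s(z)=e^{-(1-\alpha^2)/\beta},\qquad D=\sqrt{\rho^2+s^2},\\
k^2=\alpha^2+\beta\chi\log(1/D),\qquad\psi=\log(k/\alpha),\qquad\varphi=h+m\psi .
\end{gather*}
Define
\[
g=e^{2\varphi}\big(d\rho^2+dz^2+k^2\rho^2d\vartheta^2\big).
\]
We have $\alpha\le k\le1$, and $k^2=1-\frac\beta2\log(1+\rho^2/s^2)$ for $\rho\le\frac14$. So $g$ is smooth across the axis, and it is complete. On $\{\rho\ge\frac12\}$ it is locally isometric to $\hat g$. Below, constants may depend on $\alpha$, $\tau$ and the bounds for $m$, but not on $\beta_0$ or $z$.

\step2 We show that $Rc>0$ on $\{\rho\le\frac12\}$ if $\beta_0$ is small. Put $F=\varphi+\psi$ and $\Delta_0=\partial_\rho^2+\partial_z^2$. In the orthonormal frame along $\partial_\rho,\partial_z,\partial_\vartheta$, the non-zero entries of $e^{2\varphi}Rc$ are
\begin{align*}
R_{11}&=-\Delta_0\varphi-F_{\rho\rho}-(2F_\rho-\varphi_\rho)/\rho-\psi_\rho F_\rho-\varphi_zF_z,\\
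R_{22}&=-\Delta_0\varphi-F_{zz}-\varphi_\rho/\rho-\varphi_\rho F_\rho-\psi_zF_z,\\
R_{33}&=-\Delta_0F-2F_\rho/\rho-F_\rho^2-F_z^2,\\
R_{12}&=-F_{\rho z}-\psi_z/\rho-\psi_\rho F_z+\varphi_zF_\rho .
\end{align*}
The terms not involving $\psi$ form the matrix \eqref{back}, which is at least $c(1+z^2)^{-2}$ here. For $\frac14\le\rho\le\frac12$ all other terms are $O(\beta)$, so $Rc>0$ there.

For $\rho\le\frac14$ put $\kappa=\beta/2k^2$. Then $\psi_\rho=-\kappa\rho/D^2$ and $\psi_{\rho\rho}=\kappa(\rho^2-s^2)/D^4-2\psi_\rho^2$. The terms involving neither $h$ nor a $z$-derivative form the diagonal matrix with entries
\begin{align*}
P_1&=\kappa\,\frac{(1-m)\rho^2+3(1+m)s^2}{D^4}+(1+3m)\psi_\rho^2\ge\frac{c\beta}{D^2},\\
P_2&=m\Big(\frac{2\kappa s^2}{D^4}+(1-m)\psi_\rho^2\Big)\ge\frac{c\beta^2}{D^2},\\
P_3&=(1+m)\Big(\kappa\,\frac{\rho^2+3s^2}{D^4}+(1-m)\psi_\rho^2\Big)\ge\frac{c\beta}{D^2}.
\end{align*}
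We estimate the remaining terms using $h_\rho=O(\rho)$, $h_z=O(1)$, $|\beta'|+|\beta''|\le C\beta$, and $|(\log s)'|+|(\log s)''|\le C/\beta$.

Suppose first that $D\le\beta^4$. Differentiating $k^2=1-\frac\beta2\log(1+\rho^2/s^2)$ gives
\[
|\psi|+|\psi_z|\le C,\qquad|\psi_z|/\rho+|\psi_{\rho z}|\le C/D,\qquad|\psi_{zz}|\le C/\beta .
\]
So every remaining term is at most $C/(\beta D)\le C\beta^3/D^2$. These terms are absorbed by $P_1,P_2,P_3$.

Suppose next that $D\ge\beta^4$. Here $s$ and its derivatives are smaller than any power of $\beta$. Differentiating $k^2=\alpha^2+\beta\log(1/D)$ gives
\[
|\psi|+|\psi_z|+|\psi_{zz}|\le C\beta|\log\beta|,\qquad|\psi_\rho|+|\psi_{\rho z}|\le C\beta/D .
\]
The remaining diagonal terms are $O(\beta|\log\beta|)$, and are absorbed by half of \eqref{back}. The remaining off-diagonal term is $O(\beta|\log\beta|/D)$. Its square is much smaller than $P_1\cdot(1+z^2)^{-2}$, because $\beta|\log\beta|^2(1+z^2)^2\to0$ uniformly as $\beta_0\to0$. Hence $Rc>0$ everywhere.

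\step3 Let $g_0$ be the metric obtained by setting $k=\alpha$ and $\psi=0$. Then $g_0\le g\le Cg_0$, and $g=g_0$ outside the tube $\{\rho<\frac12\}$. Any radial segment can be moved out of the tube by a unit translation. Therefore
\[
d_g(0,x)=(1+o(1))\int_0^{|x|}(1+t^2)^{-\tau/2}dt\qquad\text{as }|x|\to\infty .
\]
The tube has negligible volume, so $g$ has volume ratio $\alpha(1-\tau)^2=V$. The region outside the tube contributes $8\pi\alpha(1-(1-\tau)^2)r+o(r)=8\pi(\alpha-V)r+o(r)$ to $\int_{B_0(r)}R$.

Inside the tube,
\[
R\,dV=e^h(k/\alpha)^m(R_{11}+R_{22}+R_{33})\,k\rho\,d\rho\,d\vartheta\,dz .
\]
By Step (2), $(R_{11}+R_{22}+R_{33})k\rho=-2k_\rho$ up to an error whose $L^1(d\rho)$ norm tends to $0$ as $|z|\to\infty$. So the curvature of the tube per unit of $e^hdz$ is
\[
4\pi\int_\alpha^1(k/\alpha)^{m(z)}dk+o(1).
\]
The tube has two ends. If $m$ is constant, we conclude that
\[
\lim_{r\to\infty}\frac1r\int_{B_0(r)}R=\mathcal L(\alpha,m):=8\pi\Big[\alpha-V+\int_\alpha^1(k/\alpha)^m\,dk\Big].
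\]

\step4 The function $\mathcal L$ is continuous and increasing in $m$. It satisfies $\mathcal L(\alpha,0)=8\pi(1-V)$, and $\mathcal L(\alpha,1)\to4\pi(V^{-1}-V)$ as $\alpha\downarrow V$. Choose $\alpha$ with $\mathcal L(\alpha,1)>L_2$, and then $m_1\le m_2$ in $(0,1)$ with $\mathcal L(\alpha,m_j)=L_j$.

Take $m(z)$ even, with values in $[m_1,m_2]$, and alternately equal to $m_1$ and $m_2$ on intervals $[z_l+1,z_{l+1}]$, where $z_{l+1}/z_l\to\infty$. By Step (3), the lower and upper limits are $L_1$ and $L_2$. They do not depend on the center, since $R\ge0$.
\end{proof}

\end{document}
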